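\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}

\title[A Nash theorem for lower curvature bounds]{A Nash theorem for lower curvature bounds: totally geodesic embeddings in a sphere of fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
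Put \(N=n^2+37n+1\). We show that every closed Riemannian \(n\)-manifold embeds isometrically in \(S^N\), equipped with a metric of sectional curvature greater than \(\kappa\) and arbitrarily small diameter, so that the embedding is totally geodesic on any prescribed compact set where the manifold itself has curvature greater than \(\kappa\). Thus the Gauss equation is the only obstruction, point by point, in a dimension that depends on \(n\) alone. In particular, one sphere carries positively curved metrics in which all positively curved \(n\)-manifolds, and all compact connected \(n\)-manifolds with non-empty boundary, occur as totally geodesic submanifolds. A Diophantine estimate makes the manifold an edge of a convex body of bounded dimension. We then remove its second fundamental form by changing the metric of the boundary near that edge.
\end{abstract}
\maketitle

\section{Introduction and results}

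Positive sectional curvature has recently proved far more flexible than the classical examples suggested. He, Liu and Yau \cite{HLY} constructed positively curved metrics on all homotopy \(7\)-spheres by gluing two disks. Galaz-Garc\'ia \cite{GG} carried their construction to the exotic \(8\)-sphere and to the homotopy \(10\)-spheres of order three, and later to infinitely many dimensions \cite{GG2,GG3}; see also Deng, Hu and Zhang \cite{DHZ}. Brendle and Hung \cite{BH} treated \(S^2\times S^2\), and Li and Petersen \cite{LP} treated \(S^7\times S^7\). These results raise the question of how complicated a positively curved sphere of a given dimension can be.

Totally geodesic submanifolds give a natural measure of this complexity. They inherit the curvature bound, and they underlie most of the structure theory of the subject. In small codimension they are very constrained. By Frankel's theorem \cite{Fr}, two of them meet when their dimensions are large. By Wilking's connectedness lemma \cite[Theorem~2.1]{Wi}, the inclusion of a closed totally geodesic \(M^n\) in a closed positively curved \(N\)-manifold is \((2n-N+1)\)-connected. Totally geodesic hypersurfaces of homotopy spheres are related in \cite{TG} to paths of positively curved metrics. In any codimension, Smith theory forces the fixed set of a torus acting on a sphere to be a homology sphere.

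We prove that no constraint beyond the Gauss equation survives once the dimension of the sphere passes a threshold depending only on \(n\). Throughout, \(n\ge2\), closed manifolds need not be connected, and
\[
N(n)=n^2+37n+1.
\]

\begin{theoremA}
Let \((M,g)\) be a closed Riemannian \(n\)-manifold, let \(\kappa\in\mathbb R\), and let \(Z\subset M\) be a compact set at whose points all sectional curvatures exceed \(\kappa\). For every \(N\ge N(n)\) and \(D>0\) there are a smooth metric \(\bar g\) on the standard sphere \(S^N\) with
\[
\sec_{\bar g}>\kappa,\qquad \diam(S^N,\bar g)<D,
\]
and a smooth isometric embedding \((M,g)\to(S^N,\bar g)\) whose second fundamental form vanishes near \(Z\).
\end{theoremA}

The hypothesis on \(Z\) is necessary, by the Gauss equation. No curvature assumption is made on the rest of \(M\). The case \(\kappa=0\) gives the following statement.

\begin{theoremB}
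\leavevmode
\begin{enumerate}
\item A closed Riemannian \(n\)-manifold has positive sectional curvature if and only if it is isometric to a totally geodesic submanifold of \(S^{N(n)}\) for some positively curved metric on \(S^{N(n)}\).
\item Every compact connected smooth \(n\)-manifold with non-empty boundary is diffeomorphic to a totally geodesic submanifold with boundary of \(S^{N(n)}\), for some positively curved metric on \(S^{N(n)}\).
\end{enumerate}
\end{theoremB}

For example, the exotic \(8\)-sphere of \cite{GG} is totally geodesic in a positively curved standard \(S^{361}\). Because the dimension does not depend on the metric, infinite families fit in one sphere. This rules out finiteness theorems for totally geodesic submanifolds.

\begin{corollaryC}
\leavevmode
\begin{enumerate}
\item Any finite collection of three-dimensional spherical space forms embeds disjointly and totally geodesically in \(S^{121}\) with a positively curved metric. The same holds in \(S^{309}\) for any finite collection of positively curved \(7\)-manifolds, such as Aloff--Wallach spaces \cite{AW}.
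\item For every \(D>0\), every closed smooth \(n\)-manifold is diffeomorphic to a totally geodesic submanifold of \(S^{N(n)}\) for some metric with \(\sec>-1\) and \(\diam<D\).
\end{enumerate}
\end{corollaryC}

Dimension, diameter and a lower curvature bound control the Betti numbers of a manifold \cite{GrB}, and those of the extremal subsets of an Alexandrov space \cite{Fu}. By part~(2), they do not control the Betti numbers of totally geodesic submanifolds.

The proof combines two ideas. The first is extrinsic. We embed \(M\) isometrically in a round sphere so that every geodesic curvature vector makes an acute angle with every chord issuing from the same point. Then \(M\) is an edge of a convex body, and its metric shrinks in all directions leading into that body. We obtain such an embedding by winding \(M\) rapidly around a flat torus. In a fixed dimension the image must come back very close to itself, and the main point is that badly approximable frequencies keep these returns far enough apart.

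The second idea is intrinsic. On the boundary of the body, the second fundamental form of the edge can be multiplied by a small power of the distance to the edge. Acuteness gives the leading error term a favourable sign, and the curvature of \(M\) takes over from the Gauss term as that term disappears.

Several ingredients come from earlier work. Rapid winding goes back to Nash's spirals \cite{Na}, and the Diophantine estimate is the classical norm argument \cite[Chapter~V]{Ca}. Ghomi \cite{Gh} proved that strictly convex submanifolds lie on ovaloids. That gives isometric, but not totally geodesic, embeddings in positively curved spheres, and Lemma~\ref{lem:extension} is a special case of his theorem with control on the size. Edges of convex hulls appear as extremal subsets in the work of Petrunin \cite{Pe}. Spending convexity to adjust a second fundamental form is familiar in codimension one, from Perelman's gluing theorem and its extensions \cite{RW} and from B\"ar and Hanke \cite{BaH}. As in \cite{HLY,GG}, a thin fibre is made positively curved against its base by a strictly concave warping. Here the warping is tensor-valued and the roles of base and fibre are exchanged.

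Our results do not produce new closed manifolds of positive curvature. In particular, they do not decide the question in \cite{GG3} of whether every homotopy sphere with vanishing \(\alpha\)-invariant is positively curved. We also do not know the optimal \(N(n)\); see Remark~\ref{rem:optimal}.

Section~\ref{sec:acute} constructs the acute embedding. Section~\ref{sec:thin} gives a curvature criterion for thin disk bundles, and Section~\ref{sec:edge} finds data satisfying it. Section~\ref{sec:convex} closes up the resulting tube to a convex hypersurface. Section~\ref{sec:proofs} proves the main results.

\section{Acute embeddings in bounded dimension}\label{sec:acute}

We regard the unit sphere \(S^{N+1}\) as a subset of \(\mathbb R^{N+2}\). For a submanifold \(M\subset S^{N+1}\), we write \(B\) for its second fundamental form in the sphere. The letters \(c,C\) denote positive constants whose values may change from line to line.

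\begin{definition}
A closed submanifold \(M\subset S^{N+1}\) is \emph{acute of radius} \(\rho\in(0,\pi/2)\) if all its points are at distance \(\rho\) from some \(o\in S^{N+1}\) and
\begin{equation}\label{eq:acute}
\langle B(X,X),y\rangle\ge|y-x|^2
\end{equation}
for all \(x,y\in M\) and all unit vectors \(X\in T_xM\).
\end{definition}

Put \(\omega=2^{1/4}\) and
\[
W(s)=\sum_{l=0}^3\bigl(1-\cos(\omega^ls)\bigr).
\]

\begin{lemma}\label{lem:dioph}
For all \(s\ne0\) one has \(W(s)\ge c\min\{s^2,|s|^{-2/3}\}\).
\end{lemma}

\begin{proof}
For \(|s|\le1\), the term \(l=0\) suffices. Let \(|s|\ge1\) and \(t=s/2\pi\). Let \(m_l\) be an integer nearest to \(\omega^lt\), and put \(\theta=\max_l|\omega^lt-m_l|\). Then \(W(s)\ge8\theta^2\). If all \(m_l\) vanish, then \(\theta\ge1/2\pi\) and we are done.

Otherwise \(\gamma=\sum_lm_l\omega^{3-l}\) is a nonzero algebraic integer, because \(x^4-2\) is irreducible. It satisfies \(|\gamma|\le C|t|\). For each of the other three roots \(\omega'\) of \(x^4-2\),
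\[
\sum_{l=0}^3\omega^l(\omega')^{3-l}=\frac{\omega^4-(\omega')^4}{\omega-\omega'}=0.
\]
The corresponding conjugate \(\sum_lm_l(\omega')^{3-l}\) therefore has modulus at most \(C\theta\). The norm of \(\gamma\) is a nonzero integer, so \(1\le C|t|\theta^3\).
\end{proof}

\begin{proposition}\label{prop:acute}
Let \((M,g)\) be a closed Riemannian \(n\)-manifold and let \(N\ge N(n)\). Then \((M,g)\) has acute isometric embeddings in \(S^{N+1}\) of arbitrarily small radius.
\end{proposition}

\begin{proof}
\emph{Step 1: the phase functions.}
Choose a smooth embedding \(\varphi\colon M\to\mathbb R^{2n}\), scaled so that \(g-|d\varphi|^2\) is positive definite. By G\"unther's form of the Nash theorem \cite{Gu}, every closed Riemannian \(n\)-manifold embeds smoothly and isometrically in \(\mathbb R^q\), where \(q=n(n+5)/2+5\). Hence there is \(\psi\colon M\to\mathbb R^q\) with \(|d\varphi|^2+|d\psi|^2=g\).

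Choose \(\xi_1,\dots,\xi_{4n-1}\in\mathbb R^{2n}\), any \(2n\) of which are linearly independent. After a linear change we may assume \(\sum_j\langle\xi_j,v\rangle^2=|v|^2\). A nonzero vector is orthogonal to at most \(2n-1\) of the \(\xi_j\). By compactness, for all \(v,z\in\mathbb R^{2n}\) there is therefore an index \(j\) with
\begin{equation}\label{eq:general}
|\langle\xi_j,v\rangle|\ge c|v|
\qquad\text{and}\qquad
|\langle\xi_j,z\rangle|\ge c|z|.
\end{equation}

We list \(J=4(4n-1)+q\) functions \(f_k\) on \(M\), each with a frequency \(\omega_k\). For each \(j\), we list \(\frac12\langle\xi_j,\varphi\rangle\) four times, with frequencies \(1,\omega,\omega^2,\omega^3\). We then list the components of \(\psi\), with frequency \(1\). The map \(F=(f_k)\colon M\to\mathbb R^J\) is an isometric embedding. For \(\lambda\ge1\), define
\[
\Phi=\left(\frac{e^{i\lambda\omega_kf_k}}{\lambda\omega_k}\right)_{k}\colon M\longrightarrow\mathbb C^J.
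\]
This is an isometric immersion, and \(|\Phi|\) is a constant of order \(1/\lambda\).

\emph{Step 2: the chord estimate.}
Fix \(x\ne y\) in \(M\) and a unit vector \(X\in T_xM\). Primes denote derivatives at \(x\) along the geodesic with velocity \(X\). Put
\[
d=|F(y)-F(x)|,
\qquad
\alpha_k=\lambda\omega_k\bigl(f_k(y)-f_k(x)\bigr).
\]
Differentiating twice gives
\begin{equation}\label{eq:chord}
\langle\Phi'',\Phi(y)-\Phi(x)\rangle
=\sum_k(f_k')^2(1-\cos\alpha_k)+\sum_k\frac{f_k''\sin\alpha_k}{\lambda\omega_k}.
\end{equation}
All constants below are independent of \(\lambda,x,y,X\).

Apply \eqref{eq:general} to \(v=d\varphi(X)\) and \(z=\varphi(y)-\varphi(x)\). Since \(\varphi\) is an embedding, \(|v|\ge c\) and \(cd\le|z|\le Cd\). The first sum in \eqref{eq:chord} is thus at least \(cW(s)\) for some \(s\) with \(c\lambda d\le|s|\le C\lambda d\).

The second sum is \(O(1/\lambda)\). It also equals
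\[
\langle F'',F(y)-F(x)\rangle+O(\lambda^2d^3)=O(d^2+\lambda^2d^3),
\]
because \(F''\) is normal to \(F(M)\).

If \(d\le1/\lambda\), Lemma~\ref{lem:dioph} bounds \eqref{eq:chord} below by \((c\lambda^2-C\lambda)d^2\). If \(d\ge1/\lambda\), then \(c\le|s|\le C\lambda\), and the lemma bounds it below by \(c\lambda^{-2/3}-C/\lambda\). For large \(\lambda\), the quantity \eqref{eq:chord} is therefore positive, so \(\Phi\) is injective. Since \(|\Phi(y)-\Phi(x)|\le\min\{d,C/\lambda\}\), we also obtain
\begin{equation}\label{eq:chord2}
\langle\Phi'',\Phi(y)-\Phi(x)\rangle\ge c\lambda^{4/3}|\Phi(y)-\Phi(x)|^2.
\end{equation}

\emph{Step 3: passage to the sphere.}
Identify \(M\) with its image under \(\bigl(\Phi,\sqrt{1-|\Phi|^2}\bigr)\) in \(S^{2J}\). Since \(2J=N(n)+1\), we may regard \(S^{2J}\) as a great sphere in \(S^{N+1}\). The image lies at distance \(\rho=\arcsin|\Phi|\) from \(o=(0,1)\), and \(B(X,X)=(\Phi'',0)+x\). As \(B(X,X)\perp x\),
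\[
\langle B(X,X),y\rangle=\langle(\Phi'',0),y-x\rangle-\tfrac12|y-x|^2.
\]
For large \(\lambda\), \eqref{eq:chord2} now gives \eqref{eq:acute}.
\end{proof}

\section{The curvature of thin disk bundles}\label{sec:thin}

Let \(\pi\colon E\to(M,g)\) be a vector bundle and let \(\Omega\subset E\) be compact. Let \(G\) be a smooth family of Riemannian metrics on the fibres, and let \(T\) be a section of \(\pi^*\operatorname{Sym}^2T^*M\). For \(X,Y\in T_xM\), the expression \(T(X,Y)\) is a function on \(E_x\). Its gradient and Hessian are always taken with respect to \(G\). Put
\[
\mathcal G_T(X,Y)=\langle\nabla T(X,X),\nabla T(Y,Y)\rangle-|\nabla T(X,Y)|^2.
\]
We view \(\Hess T\) as the symmetric bilinear form on \(T_xM\otimes T_wE_x\) given by
\[
\Hess T(X\otimes U,Y\otimes V)=\bigl(\Hess T(X,Y)\bigr)(U,V).
\]

\begin{definition}
The pair \((G,T)\) is \emph{\(\kappa\)-admissible} on \(\Omega\) if the following hold at every point of \(\Omega\):
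\begin{enumerate}
\item[(A1)] \(\sec_g(X,Y)-\mathcal G_T(X,Y)>\kappa\) for all orthonormal \(X,Y\);
\item[(A2)] \(G\) has positive sectional curvature;
\item[(A3)] \(\Hess T\) is positive definite.
\end{enumerate}
A family of symmetric two-tensors \(g_\delta\) near \(\Omega\) is \emph{modelled on} \((G,T)\) if
\begin{equation}\label{eq:model}
g_\delta=\pi^*g-2\delta T+\delta^2k_\delta,
\end{equation}
where \(k_\delta\) is smooth in all variables up to \(\delta=0\), and \(k_0\) restricts to \(G\) on the fibres.
\end{definition}

Families modelled on the same pair can be combined by a partition of unity independent of \(\delta\), and the result is again modelled on that pair.

\begin{proposition}\label{prop:thin}
If \((G,T)\) is \(\kappa\)-admissible on \(\Omega\) and \(g_\delta\) is modelled on it, then for all small \(\delta>0\) the tensor \(g_\delta\) is a Riemannian metric with \(\sec>\kappa\) on \(\Omega\).
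\end{proposition}

\begin{proof}
Work in a local trivialisation, with indices \(i,j,k,l\) on the base and \(\alpha,\beta,\gamma,\epsilon\) on the fibre. In the frame \((\partial_i,\delta^{-1}\partial_\alpha)\), the tensor \(g_\delta\) converges to \(g\oplus G\), so it is a metric for small \(\delta\). Its inverse satisfies
\[
g_\delta^{ij}=g^{ij}+O(\delta),\qquad
g_\delta^{i\alpha}=O(1),\qquad
g_\delta^{\alpha\beta}=\delta^{-2}\bigl(G^{\alpha\beta}+O(\delta)\bigr).
\]
Its Christoffel symbols of the first kind are
\[
\begin{aligned}
\Gamma_{ij,k}&=\Gamma^g_{ij,k}+O(\delta),&
\Gamma_{ij,\alpha}&=\delta\,\partial_\alpha T_{ij}+O(\delta^2),&
\Gamma_{i\alpha,j}&=O(\delta),\\
\Gamma_{i\alpha,\beta}&=O(\delta^2),&
\Gamma_{\alpha\beta,i}&=O(\delta^2),&
\Gamma_{\alpha\beta,\gamma}&=\delta^2\Gamma^G_{\alpha\beta,\gamma}+O(\delta^3).
\end{aligned}
\]
We use the convention in which \(R(X,Y,Y,X)\) is the numerator of the sectional curvature. For any metric,
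\[
\begin{aligned}
R_{abcd}={}&\tfrac12\bigl(\partial_a\partial_cg_{bd}+\partial_b\partial_dg_{ac}-\partial_a\partial_dg_{bc}-\partial_b\partial_cg_{ad}\bigr)\\
&+g^{ef}\bigl(\Gamma_{ac,e}\Gamma_{bd,f}-\Gamma_{ad,e}\Gamma_{bc,f}\bigr).
\end{aligned}
\]
Substitution gives
\[
\begin{aligned}
R_{ijkl}&=R^g_{ijkl}+\langle\nabla T_{ik},\nabla T_{jl}\rangle-\langle\nabla T_{il},\nabla T_{jk}\rangle+O(\delta),\\
R_{i\alpha\beta j}&=\delta\,(\Hess T_{ij})_{\alpha\beta}+O(\delta^2),\\
R_{\alpha\beta\gamma\epsilon}&=\delta^2R^G_{\alpha\beta\gamma\epsilon}+O(\delta^3),
\end{aligned}
\]
together with \(R_{ijk\alpha}=O(\delta)\) and \(R_{i\alpha\beta\gamma}=O(\delta^2)\). The first Bianchi identity and the symmetry of the Hessian give \(R_{ij\alpha\beta}=O(\delta^2)\).

Now evaluate on the vectors \(X+\delta^{-1/2}U\) and \(Y+\delta^{-1/2}V\), where \(X,Y\) are base vectors and \(U,V\) are fibre vectors. The curvature numerator minus \(\kappa\) times the squared area converges, uniformly on compact sets, to
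\[
\begin{aligned}
&\bigl(R^g(X,Y,Y,X)-\mathcal G_T(X,Y)-\kappa|X\wedge Y|^2\bigr)+R^G(U,V,V,U)\\
&\qquad+\Hess T(X\otimes V-Y\otimes U,\;X\otimes V-Y\otimes U).
\end{aligned}
\]
By (A1)--(A3), each of the three terms is nonnegative. They all vanish only if \(X\wedge Y\), \(U\wedge V\) and \(X\otimes V-Y\otimes U\) vanish, that is, only if \((X,U)\) and \((Y,V)\) are dependent. The result follows from compactness of \(\Omega\) and of the Grassmannian.
\end{proof}

\section{Straightening an acute edge}\label{sec:edge}

In this section and the next, \(M\subset S^{N+1}\) is acute of radius \(\rho\), with \(N\ge N(n)\) and induced metric \(g\). We first choose a cone in each normal space. We then construct an admissible pair on a rounded version of that cone.

\subsection{The normal cone}

Write \(o=(\cos\rho)x+(\sin\rho)e_x\). Then \(e\) is a unit normal field along \(M\). With \(b=\cot\rho\),
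\begin{equation}\label{eq:axis}
\langle e_x,y\rangle=\tfrac b2|y-x|^2\quad(y\in M),
\qquad
\langle B,e\rangle=bg.
\end{equation}
Let \(E\) be the orthogonal complement of \(e\) in the normal bundle of \(M\) in \(S^{N+1}\). Its total space has dimension \(N\). For \(y\ne x\), the component of \(y\) in \(\mathbb Re_x\oplus E_x\) has the form
\[
\langle e_x,y\rangle\bigl(e_x+\xi_x(y)\bigr),
\qquad \xi_x(y)\in E_x.
\]
This component is \(O(|y-x|^2)\), so the vectors \(\xi_x(y)\) are bounded.

\begin{lemma}\label{lem:cone}
There are \(\eta>0\) and a function \(r\colon E\to[0,\infty)\) with the following properties.
\begin{enumerate}
\item Off the zero section, \(r\) is smooth and positive. On each fibre it is convex and positively homogeneous of degree one, and its Euclidean Hessian is positive definite on \(\ker dr\).
\item \(r(\xi_x(y))\le1-2\eta\) for all \(y\ne x\).
\item \(\langle B,e+w\rangle\ge\eta g\) whenever \(r(w)\le1\).
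\end{enumerate}
\end{lemma}

\begin{proof}
For a unit vector \(X\in T_xM\), put \(m_X(w)=\langle B(X,X),e+w\rangle\). By \eqref{eq:acute} and \eqref{eq:axis}, \(m_X\ge c_1:=\min\{b,2/b\}\) at \(0\) and at every \(\xi_x(y)\). Choose \(R>2\sup|\xi_x(y)|\). Let \(dX\) be the invariant probability measure on the unit sphere of \(T_xM\), and set
\[
\Lambda_x(w)=\int e^{-A(m_X(w)-c_1/2)}\,dX+\frac{|w|^2}{R^2}.
\]
This function is smooth and has positive definite Hessian on each fibre. For large \(A\), it is at most \(1/2\) at \(0\) and at every \(\xi_x(y)\).

Suppose that \(|w|\le R\) and that \(m_X(w)\le0\) for some \(X\). Then \(m_{X'}(w)\le c_1/4\) on a set of unit vectors \(X'\) whose measure is bounded below independently of \(x,w,A\). Hence \(\Lambda_x(w)>1\) if \(A\) is large.

Thus every \(m_X\) is positive on the compact convex set \(\{\Lambda_x\le1\}\). Let \(r\) be the Minkowski functional of that set. Property (1) follows from the strict convexity of \(\Lambda_x\), and (2) and (3) follow by compactness.
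\end{proof}

\subsection{The admissible pair}

Put \(\Omega=\{r\le4\}\). Given a smooth function \(u\) on \(E\) with constant value \(u_0\) on the zero section, define
\[
p(x,w)=w+\bigl(u(x,w)-u_0\bigr)e_x,
\qquad
L=\langle B,p\rangle.
\]
For each \(x\), the map \(p(x,\cdot)\) parametrises a graph in the normal space \(\mathbb Re_x\oplus E_x\). Let \(G\) be its induced metric. Let \(\nu\) be its unit normal with \(\nu_0:=\langle\nu,e\rangle>0\). Its second fundamental form is \(h=\nu_0D^2u\), where \(D^2\) is the Euclidean Hessian on \(E_x\).

\begin{proposition}\label{prop:pair}
Let \(\kappa\le1\). Let \(\chi\colon M\to[0,1]\) be smooth, with \(\sec_g>\kappa\) on its support. There are a function \(u\), a tensor \(T\), and constants \(\varepsilon,a,c>0\) such that:
\begin{enumerate}
\item \(D^2u\ge2\varepsilon\), and \(u=u_0+\varepsilon|w|^2\) near the zero section;
\item \(\langle\nu(x,w),y\rangle\ge c|y-x|^2\) for all \((x,w)\in\Omega\) and \(y\in M\);
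\item \((G,T)\) is \(\kappa\)-admissible on \(\Omega\);
\item \(T=L\) where \(r\ge3\), and \(T=(1-\chi)L+\chi a\varepsilon|w|^2g\) near the zero section.
\end{enumerate}
\end{proposition}

\begin{proof}
We use four small parameters. We choose \(\varepsilon\) first, then \(\sigma\) and \(a\), and finally \(\tau\). The constants \(c,C\), and those implicit in \(O(\cdot)\), do not depend on them.

\emph{Step 1: the graph.}
Fix a smooth function \(f\) on \([0,\infty)\) that is constant on \([0,1/4]\), has \(f''>0\) on \((1/4,1)\), and equals \(s\) for \(s\ge1\). Then \(0\le f'\le1\) and \(f(s)\ge s\). Put
\[
u=\tau f(r/\tau)+\varepsilon|w|^2.
\]
This gives (1), and hence (A2). On \(\Omega\) we have \(r\le u\le5\) and \(|du|\le C\). In particular, \(\nu_0\ge c\), and \(G\) is uniformly comparable with the Euclidean metric.

Convexity and homogeneity of \(r\) give \(dr(\xi)\le r(\xi)\) for every \(\xi\in E_x\). By Lemma~\ref{lem:cone}(2), \(du(\xi_x(y))\le1-\eta\) on \(\Omega\) when \(\varepsilon\) is small. Therefore
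\[
\langle\nu,y\rangle=\nu_0\langle e,y\rangle\bigl(1-du(\xi_x(y))\bigr)\ge c|y-x|^2,
\]
which is (2). Differentiating twice at \(y=x\) gives
\begin{equation}\label{eq:Bnu}
B_\nu:=\langle B,\nu\rangle\ge cg.
\end{equation}

Put \(\ell=\langle B,w+ue\rangle=L+bu_0g\). Both \(u\) and \(\ell\) are restrictions of affine functions to the graph. Consequently
\begin{equation}\label{eq:linear}
\Hess u=\nu_0h,
\qquad
\Hess\ell=\Hess L=B_\nu\otimes h,
\end{equation}
and \(\nabla\ell(X,Y)\) is the part of \(B(X,Y)\) tangent to the graph. For orthonormal \(X,Y\), the Gauss equation of \(M\subset S^{N+1}\) becomes
\begin{equation}\label{eq:gauss}
\sec_g(X,Y)-\mathcal G_\ell(X,Y)=1+B_\nu(X,X)B_\nu(Y,Y)-B_\nu(X,Y)^2\ge1+c.
\end{equation}

\emph{Step 2: multiplying by a power of the height.}
Put \(m=\ell/u\). Since \(r(w/u)\le1\), Lemma~\ref{lem:cone}(3) gives \(\eta g\le m\le Cg\). By \eqref{eq:linear},
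\begin{equation}\label{eq:power}
u^{-\sigma}\Hess(u^\sigma\ell)=(B_\nu+\sigma\nu_0m)\otimes h+\frac\sigma u\,\mathcal B,
\end{equation}
where
\[
\mathcal B=du\otimes d\ell+d\ell\otimes du-(1-\sigma)\,m\otimes du^2.
\]

Let \(\varepsilon_0>0\) be a small constant, fixed below. Choose \(s_0\in(1/2,1)\) so that \(f'\ge1/2\) and \(|sf'-f|\le\varepsilon_0f/2\) for \(s\ge s_0\). If \(\varepsilon\) is small, then on \(\{s_0\tau\le r\le4\}\) the quantities \(u,r,|w|\) are comparable and
\begin{equation}\label{eq:euler}
|du(w)-u|\le\varepsilon_0u.
\end{equation}
At a point of this region, write an element of \(T_xM\otimes E_x\) as
\[
\Xi=X\otimes(w/u)+\Xi_0,
\qquad \Xi_0\in T_xM\otimes\ker dr.
\]

We have \(D^2u\ge\frac12D^2r\). The form \(D^2r\) annihilates \(w\) and is at least \(c/u\) on \(\ker dr\). By \eqref{eq:Bnu}, the first term on the right of \eqref{eq:power}, evaluated on \(\Xi\), is at least \(c|\Xi_0|^2/u\).

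By \eqref{eq:euler}, \(du(w/u)=1+O(\varepsilon_0)\) and \(d\ell(w/u)=m+O(\varepsilon_0)\). The value of \(\mathcal B\) on \(X\otimes(w/u)\) is therefore
\[
(1+\sigma)m(X,X)+O(\varepsilon_0)|X|^2.
\]
Fix \(\varepsilon_0\) so that this is at least \(\eta|X|^2/2\). This positivity is the consequence of acuteness on which the construction depends. Since \(\mathcal B\) is bounded, \(\mathcal B(\Xi,\Xi)\ge c|X|^2-C|\Xi_0|^2\). Thus
\[
u^{1-\sigma}\Hess(u^\sigma\ell)(\Xi,\Xi)\ge c\sigma|X|^2+(c-C\sigma)|\Xi_0|^2.
\]
For small \(\sigma>0\), we conclude that
\begin{equation}\label{eq:middle}
\Hess(u^\sigma\ell)>0\qquad\text{on }\{s_0\tau\le r\le4\}.
\end{equation}

\emph{Step 3: the cutoffs and condition \textup{(A3)}.}
Fix \(s_0<s_1<s_2<1\). Choose smooth functions \(\beta,\zeta\) with values in \([0,1]\), such that \(\beta=0\) on \([0,s_1]\), \(\beta=1\) on \([s_2,\infty)\), \(\zeta=1\) on \([0,2]\), and \(\zeta=0\) on \([3,\infty)\). Define
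\[
\begin{aligned}
T_*&=\beta(r/\tau)(u/5)^\sigma\ell+a(u-u_0)g,\\
T_1&=\zeta(r)T_*+(1-\zeta(r))L,\\
T&=\chi T_1+(1-\chi)L.
\end{aligned}
\]
Property (4) is immediate. The function \(\chi\) is constant on fibres, and \(\Hess L>0\) by \eqref{eq:Bnu} and \eqref{eq:linear}. So (A3) follows once \(\Hess T_1>0\). We check this on four regions.

On \(\{r\le s_1\tau\}\), we have \(\Hess T_1=a\nu_0\,g\otimes h>0\).

On \(\{s_1\tau\le r\le s_2\tau\}\), both \(f'\) and \(f''\) are bounded below, so \(h\ge c/\tau\). Here \(u\) is comparable with \(\tau\). The derivatives of \(u\) and \(\ell\) of order \(k\le2\) are \(O(\tau^{1-k})\), and the Christoffel symbols of \(G\) are \(O(1/\tau)\). Hence
\[
\Hess T_1\ge\frac{ca-C\tau^\sigma}{\tau},
\]
which is positive for small \(\tau\).

On \(\{s_2\tau\le r\le2\}\), both summands of \(T_*\) have positive definite Hessian, by \eqref{eq:middle} and \eqref{eq:linear}.

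On \(\{2\le r\le4\}\), we have \(\Hess L\ge c\varepsilon\), while \(T_1-L=O(\sigma+a+\tau)\) in the fibrewise \(C^2\) norm. Thus \(\Hess T_1>0\) when \(\sigma,a,\tau\) are small compared with \(\varepsilon\).

\emph{Step 4: condition \textup{(A1)}.}
Over points with \(\chi=0\), this is \eqref{eq:gauss}. Elsewhere we use
\[
\nabla(u^\sigma\ell)=u^\sigma(\nabla\ell+\sigma m\,\nabla u),
\]
and the bound \(\nabla T_*=O(a+\tau^\sigma)\) on \(\{r\le s_2\tau\}\). They show that at every point of \(\Omega\) there is \(\mu\in[0,1]\) with
\[
\nabla T=\mu\nabla\ell+O(\sigma+a+\tau^\sigma).
\]
Since \(\nabla\ell\) is bounded, \eqref{eq:gauss} gives
\[
\sec_g-\mathcal G_T\ge(1-\mu^2)\sec_g+\mu^2(1+c)-C(\sigma+a+\tau^\sigma).
\]
On the support of \(\chi\), both \(\sec_g\) and \(1+c\) exceed \(\kappa\) by a fixed amount. Hence (A1) holds if \(\sigma\) and \(a\), and then \(\tau\), are small enough.
\end{proof}

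\section{Closing up the tube}\label{sec:convex}

Fix \(u\) as in Proposition~\ref{prop:pair}; constants may now depend on it. For \(\delta>0\), define
\[
q_\delta(x,w)=x+\delta p(x,w),
\qquad
\iota_\delta=\frac{q_\delta}{|q_\delta|}\colon\Omega\longrightarrow S^{N+1}.
\]
Then \(\iota_\delta(x,0)=x\). We have \(|q_\delta|^2=1+\delta^2|p|^2\) and \(\langle dx,dp\rangle=-L\). It follows that the induced tensors
\[
g^0_\delta=\iota_\delta^*g_{S^{N+1}}
\]
are modelled on \((G,L)\). In particular, \(\iota_\delta\) is an immersion for small \(\delta\). We show that its image lies on a closed convex hypersurface.

\begin{lemma}\label{lem:support}
For all small \(\delta\) and every \(z\in\Omega\), there is \(\nu_\delta\in\mathbb R^{N+2}\) such that the function \(\langle\nu_\delta,q_\delta\rangle\) is positive on \(\Omega\setminus\{z\}\) and has a nondegenerate critical point with value zero at \(z\).
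\end{lemma}

\begin{proof}
Write \(z=(x,w)\), \(\nu=\nu(z)\) and \(p=p(z)\), and work in a local orthonormal trivialisation of \(E\). Put
\[
\nu_\delta=\nu-\delta\langle\nu,p\rangle x+\delta Y,
\qquad Y\in T_xM.
\]
For every \(Y\), this vector is orthogonal to \(q_\delta(z)\) and to the fibre derivatives of \(q_\delta\) at \(z\). Orthogonality to the base derivatives means
\[
\langle Y,X\rangle+\delta\langle Y,\partial_Xp\rangle=-\langle\nu,\partial_Xp\rangle
\qquad(X\in T_xM).
\]
For small \(\delta\), this has a unique and uniformly bounded solution \(Y\). Then \(\Psi=\langle\nu_\delta,q_\delta\rangle\) and its differential vanish at \(z\).

Consider \((y,w')\in\Omega\), and put \(d=|y-x|\). By Proposition~\ref{prop:pair}(2), \(\Psi(y,w')\ge cd^2-C\delta\). We may therefore assume that \(y\) lies in the chosen trivialisation. There,
\[
\begin{aligned}
\Psi(y,w')&=\langle\nu,y\rangle+\delta\langle\nu,p(x,w')-p(x,w)\rangle+O(\delta d+\delta^2)\\
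&\ge cd^2+c\delta|w'-w|^2-C\delta^2,
\end{aligned}
\]
by Proposition~\ref{prop:pair}(1) and (2). Thus \(\Psi>0\) outside a coordinate box about \(z\) of size \(C\delta\) in the base and \(C\sqrt\delta\) in the fibre.

On that box, the coordinate Hessian of \(\Psi\) has the block form
\[
\begin{pmatrix}
B_\nu+o(1)&O(\delta)\\
O(\delta)&\delta\bigl(h+o(1)\bigr)
\end{pmatrix}.
\]
This is positive definite for small \(\delta\). All estimates are uniform in \(z\), so the lemma follows.
\end{proof}

\begin{lemma}[\protect{cf.\ Ghomi \cite{Gh}}]\label{lem:extension}
Let \(P\) be a compact smooth hypersurface with boundary, contained in an open ball of \(\mathbb R^{N+1}\), and let \(\mathbf n\) be a smooth unit normal field along \(P\). Suppose that the second fundamental form is positive definite with respect to \(\mathbf n\), and that \(\langle\mathbf n(z),z'-z\rangle>0\) for all distinct \(z,z'\in P\). Then every compact subset \(P'\) of the interior of \(P\) lies in the boundary of a smooth convex body that has definite second fundamental form and is contained in the closure of that ball.
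\end{lemma}

\begin{proof}
Take the ball to be \(\{|y|<R\}\). By compactness, \(\langle\mathbf n(z),z'-z\rangle\ge2c_0|z'-z|^2\) for some \(c_0>0\). Define
\[
\phi(y)=\max\Bigl\{c_0(|y|^2-R^2),\;
\max_{z\in P}\bigl(c_0|y-z|^2-\langle\mathbf n(z),y-z\rangle\bigr)\Bigr\}.
\]
The function \(\phi-c_0|y|^2\) is a maximum of affine functions, so it is convex.

For \(y\in P\), the first entry is negative, and the expression under the inner maximum is at most \(-c_0|y-z|^2\). That maximum is thus attained only at \(z=y\), and nondegenerately. By the implicit function theorem, \(\phi\) is smooth near the interior of \(P\). It vanishes on \(P\) and has gradient \(-\mathbf n\) on its interior.

Let \(\vartheta\) be a cutoff with values in \([0,1]\), equal to one near \(P'\) and compactly supported where \(\phi\) is smooth. Let \(\phi_s\) be the convolution of \(\phi\) with a nonnegative radial mollifier of scale \(s\). Then \(\phi_s\ge\phi\) and \(D^2\phi_s\ge2c_0\). Also \(\phi_s\to\phi\) in \(C^2\) on the support of \(\vartheta\).

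For small \(s\), the function \(\vartheta\phi+(1-\vartheta)\phi_s\) is therefore smooth with positive definite Hessian. It is at least \(\phi\), and it agrees with \(\phi\) near \(P'\), where it takes negative values. Its zero sublevel set is the required body.
\end{proof}

\begin{proposition}\label{prop:hull}
Suppose that \(\rho<1\). For all small \(\delta\), the map \(\iota_\delta\) embeds \(\{r\le7/2\}\) in a closed hypersurface \(H\subset S^{N+1}\). This hypersurface is diffeomorphic to the standard \(S^N\), has sectional curvature greater than one, and has intrinsic diameter at most \(2\pi\rho\).
\end{proposition}

\begin{proof}
Project \(\iota_\delta(\Omega)\) centrally to the affine hyperplane \(\{\langle\,\cdot\,,o\rangle=1\}\). By Lemma~\ref{lem:support}, the image is embedded and satisfies the hypotheses of Lemma~\ref{lem:extension}. Since \(\tan\rho<2\rho\), for small \(\delta\) it lies in the open ball of radius \(2\rho\) about \(o\).

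Apply Lemma~\ref{lem:extension}, and let \(H\) be the central projection back to the sphere of the boundary of the resulting body. Central projection preserves definiteness of the second fundamental form. The Gauss equation thus gives \(\sec_H>1\).

Nearest-point projection maps the boundary of the ball onto the boundary of the body and is \(1\)-Lipschitz. Central projection from the hyperplane to the unit sphere is also \(1\)-Lipschitz. This proves the diameter bound.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

It remains to replace the metric of \(H\), near \(M\), by one modelled on the admissible pair \((G,T)\).

\begin{proof}[Proof of Theorem~A]
After rescaling, we may assume that \(\kappa\le1\). By Proposition~\ref{prop:acute}, we may regard \((M,g)\) as an acute submanifold of \(S^{N+1}\) of radius \(\rho<\min\{1,D/4\pi\}\). Choose \(\chi\) equal to one near \(Z\) and supported where \(\sec_g>\kappa\). Take \(u,G,T\) from Proposition~\ref{prop:pair}.

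Choose a metric connection on \(E\). Extend \(G\) to a symmetric tensor \(\widehat G\) on the total space, with the horizontal distribution as its kernel. Let \(\vartheta\colon E\to[0,1]\) be a smooth function that equals one near the zero section and is supported in \(\{r<1\}\). Define
\[
g_\delta=\vartheta\bigl(\pi^*g-2\delta T+\delta^2\widehat G\bigr)
+(1-\vartheta)\bigl(g^0_\delta+2\delta(L-T)\bigr).
\]
Both families in parentheses are modelled on \((G,T)\), and hence so is \(g_\delta\). By Proposition~\ref{prop:thin}, \(\sec_{g_\delta}>\kappa\) on \(\Omega\) for small \(\delta\). Moreover \(g_\delta\le4g^0_\delta\) for small \(\delta\), since both metrics converge to \(g\oplus G\) in the frame \((\partial_i,\delta^{-1}\partial_\alpha)\).

Fix such a \(\delta\), small enough for Proposition~\ref{prop:hull}, and let \(H\cong S^N\) be the resulting hypersurface. The map \(\iota_\delta\) identifies \(\{r<7/2\}\) with an open subset of \(H\). By Proposition~\ref{prop:pair}(4), \(g_\delta=g^0_\delta\) where \(r\ge3\). We therefore obtain a smooth metric \(\bar g\) on \(H\) by using \(g_\delta\) on this open subset and the induced metric elsewhere. It satisfies
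\[
\sec_{\bar g}>\kappa,
\qquad
\diam(H,\bar g)\le4\pi\rho<D.
\]

The zero section is horizontal, and \(T\) vanishes on it. So \(\bar g\) induces exactly \(g\) on \(M\).

Finally, consider a small neighbourhood of the zero section over the interior of \(\{\chi=1\}\). There \(u=u_0+\varepsilon|w|^2\), and
\[
\bar g=(1-2\delta a\varepsilon|w|^2)\,\pi^*g+\delta^2\widehat G.
\]
The map \(w\mapsto-w\) is an isometry of this metric, and its fixed set is the zero section. The second fundamental form of \(M\) therefore vanishes near \(Z\).
\end{proof}

\begin{proof}[Proof of Theorem~B]
For (1), apply Theorem~A with \(\kappa=0\) and \(Z=M\). The converse is the Gauss equation.

For (2), let \(Z\) be the given manifold and attach an open collar to its boundary. By Gromov's theorem \cite{GrH}, every connected noncompact manifold of dimension at least two has a possibly incomplete metric of positive sectional curvature. Restrict such a metric to \(Z\), and extend it smoothly to the double \(M\) of \(Z\). Now apply Theorem~A to \(Z\subset M\) with \(\kappa=0\).
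\end{proof}

\begin{proof}[Proof of Corollary~C]
For (1), apply Theorem~B(1) to the disjoint union, noting that \(N(3)=121\) and \(N(7)=309\). For (2), choose any metric on the manifold and scale it so that \(\sec>-1\). Then apply Theorem~A with \(\kappa=-1\) and \(Z=M\).
\end{proof}

\begin{remark}[The optimal dimension]\label{rem:optimal}
If \(\mathbb RP^n\) is totally geodesic in a positively curved \(S^N\), the inclusion is not \(2\)-connected. Wilking's lemma then gives \(N\ge2n\). The least dimension in which Theorem~B(1) holds therefore lies between \(2n\) and \(n^2+37n+1\). The quadratic term in our bound comes entirely from the Euclidean embedding theorem; the Diophantine part of the construction uses only \(32n-8\) real dimensions. Since the ambient metric is free to vary, the count that forces quadratic growth in Nash's theorem does not apply here. We do not know whether a linear bound holds.
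\end{remark}

\end{document}
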